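\documentclass[a4paper,twoside,10pt,leqno]{article}
\usepackage[english]{babel}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Oc}{\mathcal O}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ec}{\mathcal E}
\newcommand{\af}{\mathfrak a}
\newcommand{\bfr}{\mathfrak b}
\newcommand{\qf}{\mathfrak q}
\newcommand{\mf}{\mathfrak m}
\newcommand{\Qb}{\mathbf Q}
\newcommand{\Zb}{\mathbf Z}
\newcommand{\Pb}{\mathbf P}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\lct}{\operatorname{lct}}
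\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dop}{\operatorname{d}}

\begin{document}

\title{Jets of adjoint linear systems and multiplicities along curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We give, on a smooth complex projective variety of any dimension, a
  numerical criterion for the sections of an adjoint bundle $K_X+M$ to
  separate a finite subscheme $Z$, reduced or not. If separation
  fails, then some subvariety has small degree compared with its
  multiplicity along a whole curve through $Z$. This extends Reider's
  theorem to all dimensions, and for threefolds it is an unconditional
  counterpart of a criterion of Bayer, Bertram, Macr\`\i{} and Toda.
  It gives a Fujita-type bound for very ampleness, quadratic in the
  dimension, whenever the Seshadri constants are at least $1$ outside
  a finite set. For morphisms with fibres of dimension at most one we
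  prove the sharp relative form of Fujita's very ampleness conjecture,
  in every characteristic. The conjecture itself remains open.
\end{abstract}

\section{Introduction}
Let $V$ be a finite-dimensional space of sections of a line bundle $N$
on a smooth variety $X$. Much of the geometry of $V$ is contained in
its Taylor maps, which send a section to its jets.  B\"ogvad and
K\"allstr\"om \cite{BK} showed that the injectivity of these maps
governs how differential operators act on $V$, while their
surjectivity forces the operators that preserve $V$ on an open subset
to be defined on all of $X$. They computed the jet order of $V$, the
largest order for which the Taylor map is surjective, on smooth toric
varieties, and estimated it on flag varieties. In both cases a group
is available.

On an arbitrary smooth projective variety of dimension $n$ the spaces
for which one may hope for uniform results are the adjoint ones,
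$V=\Gamma(X,K_X+mL)$ with $L$ ample. Fujita \cite{Fujita} conjectured
that $K_X+mL$ is globally generated for $m\geq n+1$ and very ample for
$m\geq n+2$. The first half has a long history, including \cite{AS} and
\cite{Han}, and a proof has recently appeared \cite{OAI}. Distinct
points are separated when $m$ exceeds a bound that depends only on $n$
\cite{AS}. Tangent vectors are another matter. When $n\geq 3$ the
literature contains, as far as we know, no bound for very ampleness
that depends only on $n$; see \cite{Dao} for a list of known cases.

Three kinds of results deal with non-reduced subschemes. On a surface,
Reider \cite{Reider} and Beltrametti--Sommese \cite{BS} proved that if
$M$ is nef and $K_X+M$ fails to separate a subscheme of length $\ell$,
then $M^2\leq 4\ell$ or there is a curve of $M$-degree less than
$2\ell$. Bayer, Bertram, Macr\`\i{} and Toda \cite{BBMT} derived a
similar statement for threefolds from a conjectural
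Bogomolov--Gieseker inequality, which was later found to fail on some
polarised threefolds \cite{Schmidt}. In arbitrary dimension one must
either pass to $2K_X+mL$ \cite{De93,De96,Siu}, or use Demailly's
criterion \cite{De92}: $K_X+M$ separates $s$-jets at $x$ if the
Seshadri constant $\varepsilon(M;x)$ exceeds $n+s$. This criterion
compares the degree of each subvariety with its multiplicity at $x$.
For that reason it gives no uniform bound even on surfaces, where
Miranda found curves of degree one with a point of arbitrarily large
multiplicity \cite[Ex.~5.2.1]{La}.

Our main result is that multiplicities at points can be replaced by
multiplicities along curves. To a finite subscheme $Z$ we attach a
weight $\nu(Z)$, which is at most the Samuel multiplicity of its
ideal, and hence at most $n!$ times its length. We prove that if $M$
is nef and $K_X+M$ does not separate $Z$, then there are a curve $C$
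meeting $Z$ and a subvariety $W\supset C$, of some dimension
$1\leq d\leq n$, such that
\begin{equation}\label{intro-ineq}
  M^d\cdot W<8\,n^{2d-1}\,\nu(Z)\,\mult_CW .
\end{equation}
The last factor equals $1$ when $W$ is a curve, when $W=X$, and
whenever $W$ has isolated singularities. On a surface it is therefore
absent, and (\ref{intro-ineq}) is Reider's theorem with larger
constants.

The paper is arranged as follows. Chapter 2 recalls the Taylor map and
the facts on multiplicities that we need, and introduces the weight.
Chapter 3 contains the proof of (\ref{intro-ineq}), in the more
flexible form of Theorem~\ref{main}. The usual method is to cut down
the zero locus of a multiplier ideal one dimension at a time, and it
loses control when that locus is very singular at $Z$. We do not cut.
Instead we choose a single linear system whose self-intersection is
close to $M^n$. The cycles that it deposits in its base locus then
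have small degree (Lemma~\ref{degree}). On the other hand, these
cycles have large multiplicity along any curve on which the multiplier
ideal vanishes (Proposition~\ref{multiplicity}). The cycles are those
of St\"uckrad and Vogel \cite{SV}, and their multiplicities are
related to the Segre numbers of \cite{GG}. The degree estimate is in
the spirit of \cite{De93,ELN,EL}, and the multiplicity estimate rests
on the inequality of de Fernex, Ein and Musta\c t\u a \cite{dFEM}.

In Chapter 4 we take $M=mL$. Theorem~\ref{uniform} gives a bound for
$m$ that is linear in the weight of $Z$. It follows that the Seshadri
constant need not be tested at $Z$, but only at one point of each
curve through $Z$ (Corollary~\ref{seshadri}). For instance, if
$\varepsilon(L;y)\geq 1$ outside a finite set, or merely along one
ample divisor, then $K_X+mL$ is very ample for $m\geq\max\{16n,n^2\}$.
On a threefold, $K_X+31L$ is very ample unless some surface $S$ has
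multiplicity greater than $7\,L^2\cdot S$ along a curve
(Theorem~\ref{threefolds}). We also draw the consequence for the
differential operators that preserve $V$.

Chapter 5 treats, by a different method, morphisms whose fibres have
dimension at most one. Pulling back by Frobenius we show that every
subscheme $B$ of a fibre satisfies $2p_a(B)-2\leq K_X\cdot B$
(Theorem~\ref{genus}). The curve embedding argument of \cite{CFHR}
then shows that $K_X+3L$ is relatively very ample, which is sharp
(Corollary~\ref{relative-fujita}). This holds in every dimension and
characteristic, although Fujita's conjecture is false for surfaces in
positive characteristic \cite{GZZ}.

These results fall short of Fujita's conjecture. A bound that depends
only on $n$ would follow if the factor $\mult_CW$ could be removed
from (\ref{intro-ineq}), and we have not been able to do this, even
for $n=3$.

{\it Notation and assumptions}:\/ Varieties, subvarieties and curves
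are reduced and irreducible, and points are closed. Line bundles are
written additively. In Chapters 2--4, $X$ is a smooth complex
projective variety of dimension $n\geq 2$, and $Z\subset X$ is a
non-empty finite subscheme with ideal $I_Z$. The ideal of a point $x$
is $\mf_x$.

\section{Taylor maps}
\subsection{Generalities}
Let $N$ be a line bundle on $X$ and put $V=\Gamma(X,N)$. We say that
$N$ {\it separates}\/ $Z$ if the restriction map
$V\to\Gamma(Z,N\otimes\Oc_Z)$ is surjective. Thus $N$ is very ample
precisely when it separates all subschemes of length at most $2$.  The
Taylor map
\begin{displaymath}
  \dop^s_V:\Oc_X\otimes V\to\Pc^s_X(N)
\end{displaymath}
to the bundle of principal parts has the fibre
$V\to N_x/\mf_x^{s+1}N_x$ at $x$. Hence it is surjective at $x$ if and
only if $N$ separates the subscheme defined by $\mf_x^{s+1}$. As in
\cite{BK}, the largest such $s$ is the jet order $n_{surj}(x)$ of $V$
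at $x$.

Let $C$ be a curve and $W$ a subvariety. We write $\mult_CW$ for the
multiplicity of $W$ at a general point of $C$, which is $0$ if
$C\not\subset W$, and we extend this to cycles by linearity. By
semi-continuity, $\mult_CW\leq\mult_yW$ for every $y\in C$.

If the ideal $\af$ has a finite zero scheme, $e(\af)$ denotes the sum
of its Samuel multiplicities at the points of that scheme. The length
of $\Oc_X/\af^k$ is then $e(\af)k^n/n!+O(k^{n-1})$. More generally,
let $y$ be a point on a smooth variety, $\qf$ an $\mf_y$-primary
ideal, and $T=\sum a_iT_i$ an effective cycle of pure dimension $d$.
Put
\begin{displaymath}
  e(\qf;T)=\sum_{y\in T_i}a_i\,e(\qf\,\Oc_{T_i,y}).
\end{displaymath}
If $\mf_y^r\subset\qf$, then
\begin{equation}\label{e-upper}
  e(\qf;T)\leq r^d\mult_yT .
\end{equation}
If $d\geq 1$ and $D$ is an effective divisor that contains no
component of $T$, and whose local equation belongs to $\qf$, then
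\begin{equation}\label{e-cut}
  e(\qf;T)\leq e(\qf;D\cdot T)
\end{equation}
by \cite[Thms.~14.7 and 14.9]{Matsumura}.

\subsection{Multiplier ideals}
Our reference here is \cite[Ch.~9]{La}. Let $\af$ be a non-zero ideal
and $\rho:Y\to X$ a log resolution, with $\af\Oc_Y=\Oc_Y(-E)$. For
rational $c>0$ the multiplier ideal is
\begin{displaymath}
  \Jc(\af^c)=\rho_*\Oc_Y(K_{Y/X}-\lfloor cE\rfloor).
\end{displaymath}
It vanishes at $y$ exactly when the log canonical threshold satisfies
$\lct_y(\af)\leq c$. We use the following known facts.

\begin{prop}\label{known}
  Let $y$ be a point on a smooth complex variety of dimension $r\geq 1$,
  and let $\af$, $\bfr$ be non-zero ideals.
  \begin{enumerate}
  \item $\Jc(\af^r)\subset\af$ {\rm\cite[Thm.~9.6.21]{La}}, and
    $\Jc(\mf_y^{r+s})=\mf_y^{s+1}$ for all integers $s\geq 0$.
  \item If $H$ is a divisor that is smooth at $y$ and
    $\af\Oc_{H,y}\neq 0$, then $\lct_y(\af\Oc_H)\leq\lct_y(\af)$
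    {\rm\cite[Sec.~9.5.A]{La}}.
  \item $\lct_y(\af+\bfr)\leq\lct_y(\af)+\lct_y(\bfr)$
    {\rm\cite[Thm.~2.9]{DK}}.
  \item If $\af$ is $\mf_y$-primary, then
    $e(\af)\geq(r/\lct_y(\af))^r$ {\rm\cite{dFEM}}.
  \end{enumerate}
\end{prop}

The ideals to which we want to apply (4) are not primary, so we
truncate them.

\begin{lemma}\label{truncation}
  Let $y$ be a point on a smooth complex variety of dimension $r\geq 1$,
  let $k$ and $\sigma$ be positive integers, and let $\bfr$ be a
  non-zero ideal with $\lct_y(\bfr)\leq 1/k$. Then
  \begin{displaymath}
    e(\bfr+\mf_y^{\sigma k})\geq
    k^r\Bigl(\frac 1r+\frac 1\sigma\Bigr)^{-r}.
  \end{displaymath}
\end{lemma}
\begin{proof}
  The ideal $\bfr+\mf_y^{\sigma k}$ is $\mf_y$-primary. By
  Proposition~\ref{known}(3) its threshold is at most
  $1/k+r/(\sigma k)$. Now apply Proposition~\ref{known}(4).
\end{proof}

\subsection{The weight of a finite subscheme}
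\begin{definition}\label{weight-def}
  The {\it weight}\/ of $Z$ is
  \begin{displaymath}
    \nu(Z)=\inf\ (c/n)^n\,e(\af),
  \end{displaymath}
  where the infimum is taken over all ideals $\af$ with finite zero
  scheme and all rational $c>0$ such that $\Jc(\af^c)\subset I_Z$.
\end{definition}

\begin{lemma}\label{weight}
  Let $\ell$ be the length of $Z$.
  \begin{enumerate}
  \item $1\leq\nu(Z)\leq e(I_Z)\leq n!\,\ell$.
  \item If $Z$ is a local complete intersection, for instance if
    $\ell\leq 2$, then $\nu(Z)\leq\ell$.
  \item If $I_Z=\mf_x^{s+1}$, then $\nu(Z)\leq(1+s/n)^n\leq\exp(s)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1): If $\Jc(\af^c)\subset I_Z$, then $\lct_x(\af)\leq c$ at a point
  $x$ of $Z$, so $c^ne(\af)\geq n^n$ by Proposition~\ref{known}(4). By
  Proposition~\ref{known}(1) the pair $\af=I_Z$, $c=n$ is allowed in
  Definition~\ref{weight-def}. The last inequality is Lech's
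  \cite{Lech}.  (2): In this case $e(I_Z)=\ell$. (3): Take $\af=\mf_x$
  and $c=n+s$.
\end{proof}

\section{The surjectivity of the Taylor map for adjoint bundles}
In this chapter $M$ is a nef line bundle on $X$, and $\nu$ is a real
number such that
\begin{equation}\label{volume}
  \nu>\nu(Z)\quad\text{and}\quad M^n\geq n^n\nu .
\end{equation}

\subsection{A linear system of almost maximal degree}
\begin{prop}\label{approximation}
  There are a birational morphism $\rho:Y\to X$ from a smooth
  projective variety and an effective $\Qb$-divisor $G$ on $Y$, whose
  support together with the exceptional locus of $\rho$ is a simple
  normal crossing divisor, with the following properties.
  \begin{enumerate}
  \item The $\Qb$-divisor $A=\rho^*M-G$ is semi-ample and big, and
    $M^n-A^n<n^n\nu$.
  \item The ideal $\Jc=\rho_*\Oc_Y(K_{Y/X}-\lfloor G\rfloor)$ is
    contained in $I_Z$.
  \item If the zero locus of $\Jc$ contains no curve that meets $Z$,
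    then $K_X+M$ separates $Z$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Choose $\af$ and $c$ as in Definition~\ref{weight-def} with
  $c^ne(\af)<n^n\nu$. Let $\pi:X'\to X$ be a log resolution of $\af$,
  with $\af\Oc_{X'}=\Oc_{X'}(-E)$. Since $M$ is nef we have
  $h^0(X,kM)=M^nk^n/n!+O(k^{n-1})$. Therefore, for $ck$ an integer,
  \begin{displaymath}
    h^0\bigl(X,\Oc_X(kM)\otimes\af^{ck}\bigr)\geq
    \bigl(M^n-c^ne(\af)\bigr)\frac{k^n}{n!}+O(k^{n-1}).
  \end{displaymath}
  These sections pull back to sections of $k(\pi^*M-cE)$. Hence the
  volume of $\pi^*M-cE$ is strictly greater than $M^n-n^n\nu\geq 0$.

  By Fujita's approximation theorem \cite[Thm.~11.4.4]{La}, after a
  further modification the pull-back of $\pi^*M-cE$ is numerically the
  sum of an effective $\Qb$-divisor $F$ and an ample $\Qb$-divisor
  whose self-intersection exceeds $M^n-n^n\nu$. On this modification
  $M-cE-F$ is therefore ample (we omit the pull-backs from the
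  notation). Let $Y$ be a log resolution of $E+F$ and the exceptional
  locus over $X$, and let $G$ be the pull-back of $cE+F$. Then $A$ is
  the pull-back of an ample $\Qb$-divisor under a birational morphism,
  which gives (1). Since $G\geq cE$ and $\rho$ is a log resolution of
  $\af$, we have $\Jc\subset\Jc(\af^c)\subset I_Z$. This is (2).

  (3): By the Kawamata--Viehweg theorem \cite[Thm.~9.1.18]{La},
  \begin{displaymath}
    H^1\bigl(Y,\Oc_Y(K_Y+\rho^*M-\lfloor G\rfloor)\bigr)=0 .
  \end{displaymath}
  The Leray spectral sequence embeds $H^1(X,\Oc_X(K_X+M)\otimes\Jc)$
  in this group. Hence the sections of $K_X+M$ map onto those of
  $\Oc_X(K_X+M)\otimes\Oc_X/\Jc$. Under the assumption in (3) every
  point of $Z$ is isolated in the zero locus of $\Jc$. The sheaf
  $\Oc_X/\Jc$ then has a direct summand supported on the points of
  $Z$, and by (2) this summand maps onto $\Oc_Z$.
\end{proof}

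\subsection{Cycles in the base locus}
We keep the notation of Proposition~\ref{approximation}. Fix a
positive integer $k$ such that $kG$ is integral and $|kA|$ is free.
Then $|kA|+kG$ is the pull-back of a linear subsystem of $|kM|$. Let
$\bfr\subset\Oc_X$ be the base ideal of this subsystem. We have
$\bfr\Oc_Y=\Oc_Y(-kG)$, and so
\begin{equation}\label{J-b}
  \Jc=\Jc(\bfr^{1/k}).
\end{equation}

Let $\Sigma\subset Y$ be the union of $\rho^{-1}(\rho(\supp G))$ and
the exceptional locus of $\rho$. Put $Q_0=[Y]$. For $j=1,\dots,n-1$
choose successively $A_j\in|kA|$ that contains no component of
$Q_{j-1}$ and no component of $\Sigma\cap\supp Q_{j-1}$, and put
$Q_j=A_j\cdot Q_{j-1}$. By induction $Q_j$ is an effective cycle of
codimension $j$ with no component in $\Sigma$. Define $D_j\in|kM|$ by
$\rho^*D_j=A_j+kG$, and put
\begin{displaymath}
  P_j=\rho_*Q_j,\qquad V_j=\rho_*(kG\cdot Q_{j-1}).
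\end{displaymath}
These are effective cycles of codimension $j$ on $X$, and $P_0=[X]$.
No component of $P_j$ lies in $\rho(\supp G)$, and $D_j$ contains no
component of $P_{j-1}$. The projection formula
\cite[Prop.~2.3]{Fulton} gives an equality of cycles
\begin{equation}\label{vogel}
  D_j\cdot P_{j-1}=P_j+V_j,\qquad j=1,\dots,n-1 .
\end{equation}
Thus $V_j$ is the part of the $j$th intersection that falls into the
base locus. We first bound its degree.

\begin{lemma}\label{degree}
  $\displaystyle\sum_{j=1}^{n-1}k^{-j}\,M^{n-j}\cdot V_j<n^n\nu$.
\end{lemma}
\begin{proof}
  We have $k^{-j}M^{n-j}\cdot V_j=(\rho^*M)^{n-j}\cdot G\cdot A^{j-1}$.
  Since $G=\rho^*M-A$,
  \begin{displaymath}
    \sum_{j=1}^{n}(\rho^*M)^{n-j}\cdot G\cdot A^{j-1}=M^n-A^n<n^n\nu .
  \end{displaymath}
  The term with $j=n$ is $G\cdot A^{n-1}$, which is non-negative.
\end{proof}

Next we bound the multiplicities from below.

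\begin{prop}\label{multiplicity}
  Let $C$ be a curve in the zero locus of $\Jc$. Then for every
  positive integer $\sigma$
  \begin{displaymath}
    \sum_{j=1}^{n-1}\sigma^{n-1-j}\,k^{-j}\mult_CV_j\ \geq\
    \Bigl(\frac 1{n-1}+\frac 1\sigma\Bigr)^{-(n-1)} .
  \end{displaymath}
\end{prop}
\begin{proof}
  The curve $C$ lies in $\rho(\supp G)$, so it is not a component of
  $P_{n-1}$. Choose a general point $y\in C$. Then
  $y\notin\supp P_{n-1}$, and $\mult_yV_j=\mult_CV_j$ for all $j$.
  Let $H$ be a general hyperplane section through $y$, in some
  projective embedding of $X$. All the cycles $P_j$, $V_j$ with
  $j\leq n-1$ have positive dimension. Hence $H$ contains none of their
  components, nor a component of the tangent cone at $y$ of any of
  them. Therefore \cite[Cor.~12.4]{Fulton}
  \begin{equation}\label{slice}
    \mult_y(H\cdot V_j)=\mult_yV_j=\mult_CV_j .
  \end{equation}
  Moreover $H$ is smooth at $y$ and $\bfr\Oc_{H,y}\neq 0$.

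  We now work in the local ring $\Oc_{H,y}$, of dimension $n-1$, with
  maximal ideal $\mf$. Put $\qf=\bfr\Oc_{H,y}+\mf^{\sigma k}$. By
  (\ref{J-b}) we have $\lct_y(\bfr)\leq 1/k$, and by
  Proposition~\ref{known}(2) the same holds for $\bfr\Oc_H$. So
  Lemma~\ref{truncation} gives
  \begin{equation}\label{q-lower}
    e(\qf)\geq k^{n-1}\Bigl(\frac 1{n-1}+\frac 1\sigma\Bigr)^{-(n-1)} .
  \end{equation}

  To estimate $e(\qf)$ from above, let $1\leq j\leq n-1$. The cycle
  $H\cdot P_{j-1}$ has dimension $n-j\geq 1$. None of its components
  lies in $D_j$, for such a component would be a component of
  $D_j\cdot P_{j-1}=P_j+V_j$ contained in $H$. Proper intersections
  with Cartier divisors commute \cite[Cor.~2.4.2]{Fulton}, so
  (\ref{vogel}) gives
  \begin{displaymath}
    D_j\cdot(H\cdot P_{j-1})=H\cdot P_j+H\cdot V_j .
  \end{displaymath}
  A local equation of $D_j$ belongs to $\bfr$, so its restriction to
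  $H$ belongs to $\qf$. By (\ref{e-cut}), (\ref{e-upper}) and
  (\ref{slice}),
  \begin{align*}
    e(\qf;H\cdot P_{j-1})&\leq e(\qf;H\cdot P_j)+e(\qf;H\cdot V_j)\\
    &\leq e(\qf;H\cdot P_j)+(\sigma k)^{n-1-j}\mult_CV_j .
  \end{align*}
  Here $e(\qf;H\cdot P_0)=e(\qf)$, and $e(\qf;H\cdot P_{n-1})=0$ since
  $y\notin\supp P_{n-1}$. Summing over $j$ we obtain
  \begin{displaymath}
    e(\qf)\leq\sum_{j=1}^{n-1}(\sigma k)^{n-1-j}\mult_CV_j .
  \end{displaymath}
  Compare this with (\ref{q-lower}) and divide by $k^{n-1}$.
\end{proof}

\subsection{The numerical criterion}
\begin{thm}\label{main}
  Let $X$ be a smooth complex projective variety of dimension
  $n\geq 2$, $M$ a nef line bundle, and $Z$ a non-empty finite
  subscheme. Let $\nu>\nu(Z)$ be a real number and $\sigma$ a positive
  integer, and put
  \begin{displaymath}
    \kappa=n^n\Bigl(\frac 1{n-1}+\frac 1\sigma\Bigr)^{n-1}.
  \end{displaymath}
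  Assume that
  \begin{enumerate}
  \item $M^n\geq n^n\nu$;
  \item $M^d\cdot W\geq\kappa\,\sigma^{d-1}\,\nu\,\mult_CW$ for every
    curve $C$ that meets $Z$ and every subvariety $W\supset C$ of
    dimension $d\leq n-1$.
  \end{enumerate}
  Then $K_X+M$ separates $Z$.
\end{thm}
\begin{proof}
  By (1) we are in the situation (\ref{volume}). Suppose that $K_X+M$
  does not separate $Z$. By Proposition~\ref{approximation}(3) there
  is a curve $C$ that meets $Z$ and lies in the zero locus of $\Jc$.
  Apply (2), with $d=n-j$, to the components of $V_j$ that contain
  $C$. The remaining components have non-negative degree, since $M$ is
  nef. Hence
  \begin{displaymath}
    M^{n-j}\cdot V_j\geq\kappa\,\sigma^{n-1-j}\,\nu\,\mult_CV_j .
  \end{displaymath}
  Lemma~\ref{degree} and Proposition~\ref{multiplicity} now give
  \begin{displaymath}
    n^n\nu>\kappa\nu\sum_{j=1}^{n-1}\sigma^{n-1-j}k^{-j}\mult_CV_j
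    \geq\kappa\nu\Bigl(\frac 1{n-1}+\frac 1\sigma\Bigr)^{-(n-1)}=n^n\nu ,
  \end{displaymath}
  which is a contradiction.
\end{proof}

\begin{cor}\label{reider}
  If $M$ is nef and $K_X+M$ does not separate $Z$, then there are a
  curve $C$ that meets $Z$ and a subvariety $W\supset C$, of dimension
  $1\leq d\leq n$, such that
  \begin{displaymath}
    M^d\cdot W<8\,n^{2d-1}\,\nu(Z)\,\mult_CW .
  \end{displaymath}
\end{cor}
\begin{proof}
  Assume that there is no such pair. Take $\sigma=(n-1)^2$ and
  $\nu=\frac{16}{15}\nu(Z)$. Then
  \begin{displaymath}
    \kappa=n\Bigl(1+\frac 1{n-1}\Bigr)^{2(n-1)}<n\exp(2)<\frac{15}2\,n,
  \end{displaymath}
  so $\kappa\sigma^{d-1}\nu\leq 8n^{2d-1}\nu(Z)$. Thus condition (2) in
  Theorem~\ref{main} holds. Condition (1) follows by taking $W=X$.
\end{proof}

\begin{remark}
  For $n=2$, letting $\sigma$ grow in Theorem~\ref{main} shows that
  $K_X+M$ separates $Z$ if $M^2>4\nu(Z)$ and $M\cdot C>4\nu(Z)$ for
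  all curves $C$ meeting $Z$. For a local complete intersection of
  length $\ell$ this is the bound of \cite{Reider,BS} for $M^2$, and
  twice their bound for curves.
\end{remark}

\section{Powers of an ample line bundle}
\subsection{Uniform bounds}
Let $L$ be ample. We will use the inequality
\begin{equation}\label{sesh-ineq}
  L^d\cdot W\geq\varepsilon(L;y)^d\mult_yW ,
\end{equation}
valid for all subvarieties $W$ of dimension $d\geq 1$
\cite[Prop.~5.1.9]{La}.

\begin{definition}
  Let $\delta(L;Z)$ be the largest number $\delta\leq 1$ such that
  \begin{displaymath}
    L^d\cdot W\geq\delta^{d-1}\mult_CW
  \end{displaymath}
  for every curve $C$ that meets $Z$ and every subvariety $W\supset C$,
  where $d=\dim W$. Define $\delta(L)$ in the same way, allowing all
  curves $C$.
\end{definition}

The condition is automatic when $W$ is a curve, since $L\cdot C\geq 1$.
It is also automatic when $W$ is smooth at the general point of $C$.
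In particular $\delta(L)=1$ on every surface. In general
$\delta(L)>0$, by (\ref{sesh-ineq}) and Seshadri's criterion for
ampleness.

\begin{thm}\label{uniform}
  Let $L$ be an ample and $N$ a nef line bundle on $X$. Then
  $K_X+mL+N$ separates $Z$ when
  \begin{displaymath}
    m\geq\max\Bigl\{8n\,\nu(Z),\ \frac{n^2}{\delta(L;Z)}\Bigr\}.
  \end{displaymath}
  In particular, assume that $m\geq n^2/\delta(L)$. Then $K_X+mL+N$
  \begin{enumerate}
  \item is very ample if $m\geq 16n$;
  \item has jet order at least $s$ at every point if
    $m\geq 8n(1+s/n)^n$;
  \item separates all subschemes of length $\ell$ if
    $m\geq 8n\cdot n!\,\ell$.
  \end{enumerate}
\end{thm}
\begin{proof}
  Put $\delta=\delta(L;Z)$. For $C\subset W$ as in
  Corollary~\ref{reider} we have
  \begin{displaymath}
    (mL+N)^d\cdot W\geq m\,(m\delta)^{d-1}\mult_CW\geq
    8n\,\nu(Z)\,n^{2d-2}\mult_CW .
  \end{displaymath}
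  So Corollary~\ref{reider} gives the first assertion. The others
  follow from Lemma~\ref{weight}.
\end{proof}

\begin{cor}\label{seshadri}
  Let $\varepsilon>0$. Assume that every curve that meets $Z$ contains
  a point $y$ with $\varepsilon(L;y)\geq\varepsilon$. Then $K_X+mL$
  separates $Z$ when
  \begin{displaymath}
    m\varepsilon\geq\max\{8n\,\nu(Z),\ n^2\}.
  \end{displaymath}
  The assumption holds for every $Z$ if
  $\varepsilon(L;y)\geq\varepsilon$ outside a countable set, or if
  $\varepsilon(L;y)\geq\varepsilon$ at all points of one effective
  ample divisor.
\end{cor}
\begin{proof}
  Let $C\subset W$ be as in Corollary~\ref{reider}, and let $y\in C$ be
  a point as in the statement. By (\ref{sesh-ineq}),
  \begin{displaymath}
    (mL)^d\cdot W\geq(m\varepsilon)^d\mult_yW\geq
    8n^{2d-1}\nu(Z)\mult_CW .
  \end{displaymath}
  The last assertion holds because a curve is uncountable and meets
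  every effective ample divisor.
\end{proof}

\subsection{Threefolds}
On a threefold the factor $\mult_CW$ can only matter for surfaces, and
only for surfaces that are not normal.

\begin{thm}\label{threefolds}
  Let $X$ be a smooth complex projective threefold.
  \begin{enumerate}
  \item Let $M$ be nef, and assume that
    \begin{displaymath}
      M^3>27\,\nu(Z),\qquad M^2\cdot S\geq 61\,\nu(Z)\mult_CS,\qquad
      M\cdot C\geq 16\,\nu(Z)
    \end{displaymath}
    for all curves $C$ that meet $Z$ and all surfaces $S\supset C$.
    Then $K_X+M$ separates $Z$.
  \item Let $L$ be ample and $m\geq 31$. If $K_X+mL$ does not separate
    a subscheme $Z$ of length at most $2$, then there are a curve $C$
    that meets $Z$ and a surface $S\supset C$ with
    \begin{displaymath}
      \mult_CS>\frac{m^2}{122}\,L^2\cdot S>7\,L^2\cdot S .
    \end{displaymath}
  \end{enumerate}
\end{thm}
\begin{proof}
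  Take $\sigma=4$ in Theorem~\ref{main}. Then $\kappa=243/16<16$ and
  $\kappa\sigma=243/4<61$. For (1), choose $\nu$ slightly larger than
  $\nu(Z)$.

  For (2), choose $\nu=488/243$, which is larger than $2\geq\nu(Z)$.
  Then $\kappa\nu=61/2$ and $\kappa\sigma\nu=122$. With $M=mL$ the
  conditions on $M^3$ and on curves hold. Hence the condition on
  surfaces must fail.
\end{proof}

\begin{remark}
  The criterion of \cite{BBMT} for a subscheme of length $\ell$ and an
  ample $M$ requires $M^3>49\ell$, $M\cdot C\geq 3\ell$, and
  $M^2\cdot D\geq 7\ell$ for certain divisor classes $D$. It also
  assumes the conjectural inequality mentioned in the introduction.
  Since $\nu(Z)\leq 6\ell$, Theorem~\ref{threefolds}(1) has the same
  shape. It needs no conjecture, at the price of larger constants and
  of the factor $\mult_CS$.
\end{remark}

\subsection{Differential operators preserving $V$}
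Let $\Dc^s(N)=\mathcal Hom_{\Oc_X}(\Pc^s_X(N),N)$ be the sheaf of
differential operators of order at most $s$ on a line bundle $N$. The
extension argument of \cite[Sec.~4.2]{BK} now applies to adjoint
systems, with an explicit range of orders.

\begin{cor}\label{operators}
  Let $L$ be ample, and put $N=K_X+mL$ and $V=\Gamma(X,N)$, where
  \begin{displaymath}
    m\geq\max\{8n(1+s/n)^n,\ n^2/\delta(L)\}.
  \end{displaymath}
  For every non-empty open subset $U\subset X$, restriction is a
  bijection
  \begin{displaymath}
    \Gamma(X,\Dc^s(N))\to
    \{P\in\Gamma(U,\Dc^s(N))\ \vert\ P\cdot V\subset V\},
  \end{displaymath}
  and an operator in this space is determined by its action on $V$.
\end{cor}
\begin{proof}
  Global operators preserve $V$, and restriction is injective. Let $P$
  be an operator on $U$ that preserves $V$. Define
  $\tilde P:\Oc_X\otimes V\to N$ by $1\otimes v\mapsto P\cdot v$. On
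  $U$ we have $\tilde P=P\circ\dop^s_V$, so $\tilde P$ kills the kernel
  of $\dop_V^s$ there. It does so everywhere, as $N$ is torsion free.
  By Theorem~\ref{uniform} the map $\dop^s_V$ is surjective. Hence
  $\tilde P$ factors in a unique way through $\Pc^s_X(N)$, which gives
  both assertions.
\end{proof}

\subsection{Examples}
The bundle $K_{\Pb^n}+\Oc(m)$ separates $\ell$ distinct points on a
line only when $m\geq n+\ell$. Hence the linear growth in $\nu(Z)$ in
Theorem~\ref{uniform} cannot be improved.

The invariant $\delta(L)$ can be $1$ regardless of the Seshadri
constants along the fibres of a morphism. Let $f:X\to T$ be a morphism
to a projective variety, with fibres of dimension at most $1$. Let
$L_0$ be ample on $X$ and $H$ very ample on $T$, and put
$L=L_0+af^*H$. The number $\varepsilon_0=\inf_y\varepsilon(L_0;y)$ is
positive. If $y\in W$ and $d=\dim W\geq 2$, some member of $|H|$
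passes through $f(y)$ without containing $f(W)$. By (\ref{sesh-ineq}),
\begin{displaymath}
  L^d\cdot W\geq a\,L_0^{d-1}\cdot f^*H\cdot W\geq
  a\,\varepsilon_0^{d-1}\mult_yW .
\end{displaymath}
Hence $\delta(L)=1$ for large $a$. On the other hand,
$\varepsilon(L;x)\leq L_0\cdot C/\mult_xC$ for every curve $C$ through
$x$ in a fibre, whatever the value of $a$.

Finally, $\delta(L)$ has no universal lower bound when $n\geq 3$. Take
a Miranda surface $(S,L_0)$, with a curve $\Gamma$ of degree $1$ that
has a point $x$ of multiplicity $\mu$. On $X=S\times\Pb^1$, with
$L=L_0\boxtimes\Oc(1)$, the surface $\Gamma\times\Pb^1$ has degree $2$
and multiplicity $\mu$ along $\{x\}\times\Pb^1$. Thus
$\delta(L)\leq 2/\mu$. Nevertheless $K_X+4L$ is very ample, by Reider's
theorem on $S$. So the condition involving $\delta(L)$ in
Theorem~\ref{uniform} is not necessary.

\section{Morphisms with one-dimensional fibres}
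In this chapter the ground field is algebraically closed of arbitrary
characteristic, $X$ is a smooth variety of dimension $n\geq 1$, not
necessarily complete, and $f:X\to T$ is a projective morphism of
varieties whose fibres have dimension at most $1$. Then $R^2f_*$
vanishes on coherent sheaves, so $R^1f_*$ is right exact. If $B$ is a
closed subscheme supported in a fibre and $N$ is a line bundle,
$N\cdot B$ denotes the degree of $N$ on the one-dimensional part of the
cycle of $B$. For a vector bundle $\Ec$ of rank $r$, Riemann--Roch
reads
\begin{equation}\label{RR}
  \chi(\Ec\otimes\Oc_B)=r\,\chi(\Oc_B)+\det\Ec\cdot B .
\end{equation}

\subsection{The genus of a subscheme of a fibre}
For a fibre of a flat family of curves the next inequality is an
equality, by adjunction. The point is that $B$ need be neither reduced
nor a local complete intersection.

\begin{thm}\label{genus}
  If $B\subset X$ is a closed subscheme supported in a fibre of $f$,
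  then
  \begin{displaymath}
    2\chi(\Oc_B)+K_X\cdot B\geq 0 .
  \end{displaymath}
\end{thm}
\begin{proof}
  We may assume that $T$ is affine.

  a) Assume first that the characteristic is $p>0$. Let $q$ be a power
  of $p$, and let $\Phi:X\to X$ be the corresponding power of the
  absolute Frobenius morphism. It is finite and flat of degree $q^n$.
  Write $\equiv$ for equality of degrees on all complete curves. For a
  line bundle $A$ we have
  $\det\Phi_*A=\det\Phi_*\Oc_X+\operatorname{Nm}(A)$, where
  $\operatorname{Nm}$ is the norm along $\Phi$. Since $\Phi^*A=qA$ and
  $\operatorname{Nm}(\Phi^*A)=q^nA$, this gives
  \begin{equation}\label{det}
    \det\Phi_*A\equiv\det\Phi_*\Oc_X+q^{n-1}A .
  \end{equation}
  By duality for a finite morphism,
  $\Phi_*\omega_X\cong(\Phi_*\Oc_X)^*\otimes\omega_X$. Taking
  determinants and using (\ref{det}) with $A=K_X$, we get
  \begin{displaymath}
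    2\det\Phi_*\Oc_X\equiv(q^n-q^{n-1})K_X .
  \end{displaymath}
  The ground field is perfect, so $\Phi_*$ does not change the
  dimensions of cohomology groups. The projection formula and
  (\ref{RR}) therefore give
  \begin{align*}
    \chi(\Phi^*\Oc_B\otimes A)&=\chi(\Oc_B\otimes\Phi_*A)\\
    &=q^n\Bigl(\chi(\Oc_B)+\tfrac 12K_X\cdot B\Bigr)
    +q^{n-1}\bigl(A-\tfrac 12K_X\bigr)\cdot B .
  \end{align*}
  Now fix $A$ such that $H^1(X,A)=0$, using Serre's vanishing theorem.
  For every $q$ the sheaf $\Phi^*\Oc_B\otimes A$ is a quotient of $A$
  supported in a fibre. Its first cohomology vanishes, by the right
  exactness of $R^1f_*$. Hence the left-hand side above is
  non-negative. Divide by $q^n$ and let $q\to\infty$.

  b) In characteristic $0$, spread out $X$, $T$, $f$ and $B$ over a
  finitely generated $\Zb$-subalgebra of the ground field. After
  localising this algebra we may assume that the model of $X$ is
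  smooth, that the model of $f$ is projective with fibres of dimension
  at most $1$, and that the model of $B$ is flat, proper, and
  supported over a section of the model of $T$. By (\ref{RR}),
  \begin{displaymath}
    2\chi(\Oc_B)+K_X\cdot B=\chi(\Oc_B)+\chi(\omega_X\otimes\Oc_B),
  \end{displaymath}
  and this number is constant in the family. It is non-negative over a
  geometric point of positive characteristic, by a).
\end{proof}

\begin{remark}
  Inequalities for Chern characters have been proved before by pulling
  back along an endomorphism and comparing Riemann--Roch with a
  vanishing theorem; see for instance the use of the toric Frobenius
  in \cite{BMSZ}. In \cite{BBMT} the corresponding control of curves
  comes from applying the conjectural inequality to their ideal
  sheaves.
\end{remark}

\subsection{Separation along the fibres}
\begin{thm}\label{relative}
  Let $M$ be an $f$-ample line bundle and $Z\subset X$ a finite
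  subscheme of length $\ell$. If $M\cdot C>\ell$ for every curve $C$
  that meets $Z$ and lies in a fibre of $f$, then
  \begin{displaymath}
    R^1f_*\bigl(\Oc_X(K_X+M)\otimes I_Z\bigr)=0 .
  \end{displaymath}
\end{thm}
\begin{proof}
  We follow the duality argument of \cite{CFHR}. Put
  $N=\Oc_X(K_X+M)$ and $\Gc=N\otimes I_Z$. Suppose that $R^1f_*\Gc$ is
  non-zero at a point $t$, and let $F$ be the scheme-theoretic fibre
  over $t$. Since $R^1f_*$ is right exact, $H^1(F,\Gc\otimes\Oc_F)$ is
  the fibre of $R^1f_*\Gc$ at $t$, and so it is non-zero. In particular
  $\dim F=1$. By duality \cite[III.7]{Hartshorne} there is a non-zero
  map $\Gc\otimes\Oc_F\to\omega_F$. Let $\Hc$ be its image, and let
  $B\subset F$ be the subscheme defined by the annihilator of $\Hc$.

  The sheaf $\omega_F$ has no non-zero subsheaf of finite length, so
  the same is true of $\Hc$ and of $\Oc_B$. Thus $B$ is
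  Cohen--Macaulay of pure dimension $1$, and
  $\Hc\subset\mathcal Hom(\Oc_B,\omega_F)=\omega_B$. Outside $Z$ the
  sheaf $\Hc$ is a quotient of the line bundle $N$, so there it equals
  $N\otimes\Oc_B$. Therefore $\Hc$ and the image of
  $\Gc\to N\otimes\Oc_B$ are two quotients of $\Gc$ that agree outside
  $Z$. Neither has a non-zero subsheaf of finite length, so they
  coincide. If $\ell'\leq\ell$ is the length of $Z\cap B$, it follows
  that
  \begin{displaymath}
    \chi(\Hc)=\chi(\Oc_B)+(K_X+M)\cdot B-\ell' .
  \end{displaymath}
  At each generic point of $B$ the sheaves $\Oc_B$ and $\omega_B$ have
  the same length. Hence $\omega_B/\Hc$ has finite length, and
  $\chi(\Hc)\leq\chi(\omega_B)=-\chi(\Oc_B)$. Together with
  Theorem~\ref{genus} this gives
  \begin{displaymath}
    M\cdot B\leq\ell'-\bigl(2\chi(\Oc_B)+K_X\cdot B\bigr)\leq\ell' .
  \end{displaymath}
  Since $M$ is $f$-ample, $M\cdot B>0$, and so $B$ meets $Z$. A
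  component $C$ of $B$ that meets $Z$ then has
  $M\cdot C\leq M\cdot B\leq\ell$, contrary to the assumption.
\end{proof}

\begin{cor}\label{relative-fujita}
  Let $L$ be $f$-ample. If $m\geq\ell+1$, then
  \begin{displaymath}
    f_*\Oc_X(K_X+mL)\to f_*\bigl(\Oc_X(K_X+mL)\otimes\Oc_Z\bigr)
  \end{displaymath}
  is surjective for every subscheme $Z$ of length $\ell$. In
  particular $K_X+mL$ is $f$-generated for $m\geq 2$ and $f$-very ample
  for $m\geq 3$.
\end{cor}
\begin{proof}
  Apply Theorem~\ref{relative} to $M=mL$.
\end{proof}

The projection $\Pb^1\times T\to T$, with $T$ smooth and $L=\Oc(1)$,
shows that the bound $\ell+1$ is sharp for every $\ell\geq 1$ and every
$n$.

\end{document}
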